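\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\title[]{The density of states determines a generic periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Periodic Schr\"odinger operator, density of states, heat invariants,
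Floquet isospectrality, inverse spectral problem.}
\thanks{{\em 2020 Mathematics Subject Classification.} Primary: 35R30.
Secondary: 35J10, 35P05, 58J53.}

\begin{document}

\begin{abstract}
Let $d\geq2$ and let $\Gamma\subset\R^d$ be any lattice. We show that for a
Baire generic real potential $V\in C^\infty(\R^d/\Gamma)$, each of the
following determines $V$ up to a Euclidean motion:
\begin{enumerate}
\item the integrated density of states of $-\Delta+V$;
\item the eigenvalues of $-\Delta+V$ at a single quasimomentum.
\end{enumerate}
Uniqueness holds among all real smooth periodic potentials, whatever their
period lattices. Both statements follow from a stronger one: a generic $V$ is
already determined by its local heat invariants. In the plane, (1) is a
continuous counterpart of a theorem of Gieseker, Kn\"orrer and Trubowitz on
discrete operators.
\end{abstract}

\maketitle

\section{Introduction and main results}

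Let $\Gamma$ be a lattice in $\R^d$. We consider the Schr\"odinger equation
\begin{equation}\label{eq}
-\Delta u+Vu=\lambda u,\qquad u(x+\gamma)=e^{ik\cdot\gamma}u(x),\quad
\gamma\in\Gamma,
\end{equation}
where $k\in\R^d$ and $V$ is $\Gamma$-periodic. Throughout, a \emph{potential}
is a real smooth function on $\R^d$ that is periodic with respect to some
lattice. Let $\sigma_k(V)$ be the eigenvalues of \eqref{eq}, with
multiplicity. The family $(\sigma_k(V))_{k}$ is the Floquet spectrum. Counting
the eigenvalues below $\lambda$, averaging over $k$ and dividing by the volume
of $\R^d/\Gamma$ gives the integrated density of states
$\mathcal N_V(\lambda)$. Its Laplace transform has an expansion
\begin{equation}\label{heat}
(4\pi t)^{d/2}\int e^{-t\lambda}\,d\mathcal N_V(\lambda)\sim
\sum_{j\geq0}\alpha_j(V)\frac{(-t)^j}{j!},\qquad t\downarrow0 .
\end{equation}
The \emph{heat invariants} $\alpha_j(V)$ are averages of universal polynomials
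in $V$ and its derivatives.

\begin{definition}
Potentials $V$ and $Y$, possibly with different lattices, are \emph{heat
equivalent}, written $V\sim Y$, if $\alpha_j(V)=\alpha_j(Y)$ for all $j$. They
are \emph{congruent} if $Y(x)=V(gx+y)$ for some $g\in O(d)$ and $y\in\R^d$.
\end{definition}

For $d=1$ a typical potential lies on an infinite dimensional torus of Floquet
isospectral potentials \cite{MT}. Such tori give isospectral families of
separable potentials in every dimension. Separability is itself detected by
the Floquet spectrum in many settings \cite{ERT1,GK,Kap}, and Liu \cite{Liu}
proved this for real potentials on $\Z^d$ with arbitrary periods. Behind these
works is the expectation that, for $d\geq2$, non-uniqueness is exceptional;
see the survey \cite{Ku}. This leads to two questions.
\begin{enumerate}
\item[Q1.] Is a generic potential determined by its Floquet spectrum, or even
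by one $\sigma_k(V)$?
\item[Q2.] Is a generic potential determined by the single function
$\mathcal N_V$?
\end{enumerate}

The classical result on Q1 is due to Eskin, Ralston and Trubowitz.

\begin{theorem}\cite{ERT1,ERT2}\label{old1}
Let $d=2$, and suppose that $|\gamma|=|\gamma'|$ implies $\gamma=\pm\gamma'$
in $\Gamma$. There is a set of analytic potentials, dense in
$C^\infty(\R^2/\Gamma)$, each of which is determined by its Floquet spectrum
up to $V(x)\mapsto V(\pm x+y)$. Among analytic potentials, $\sigma_0$
suffices.
\end{theorem}

Waters \cite{Wa} enlarged the class of rigid planar potentials, and Veliev
\cite{Ve} reconstructed a special class of three dimensional potentials from
the Floquet spectrum. Saburova \cite{Sa} recently proved generic Floquet
uniqueness on the hexagonal and Kagome graphs. Question Q2 is the subject of
the monograph of Gieseker, Kn\"orrer and Trubowitz, who treated a discrete
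model by algebraic geometry (see also \cite{Pe}).

\begin{theorem}\cite{GKT}\label{old2}
Consider discrete Schr\"odinger operators on $\Z^2$ whose two periods are
distinct odd primes. For generic potentials, and up to the obvious symmetries,
the density of states determines the Bloch variety, and the Bloch variety
determines the potential.
\end{theorem}

We know of no earlier answer to Q2 for the operator \eqref{eq}. Related
reconstruction problems can fail: different difference operators may have the
same density of states \cite{BGM}.

We answer Q1 and Q2 in every dimension $d\geq 2$ and for every lattice. Only
the coefficients in \eqref{heat} are needed.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\Gamma\subset\R^d$ be a lattice. There is a residual set
$\mathcal G\subset C^\infty(\R^d/\Gamma;\R)$ with the following property. If
$V\in\mathcal G$ and $Y$ is any potential with $Y\sim V$, then $Y$ is
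congruent to $V$.
\end{theorem}

\begin{corollary}\label{cor}
Let $V\in\mathcal G$, and let $Y$ be a potential with any period lattice. Then
$Y$ is congruent to $V$ in each of the following cases:
\begin{enumerate}
\item $\mathcal N_Y=\mathcal N_V$;
\item $d$ is odd and $\mathcal N_Y(\lambda)-\mathcal N_V(\lambda)
=O(\lambda^{-n})$ as $\lambda\to+\infty$, for every $n$;
\item $\sigma_{k'}(Y)=\sigma_k(V)$ for one pair $k,k'\in\R^d$.
\end{enumerate}
\end{corollary}

By the examples above, neither genericity nor the hypothesis $d\geq2$ can be
dropped. Genericity is meant in the sense of Baire. We do not describe the
exceptional set, and the proof gives no reconstruction algorithm.

Let us explain the method. The invariants used in \cite{ERT1,ERT2} come from
closed geodesics of the torus, and they separate the directions in the dual
lattice. The numbers $\alpha_j$ are rotation invariant and do not do this. We
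add to $V$ a few weak waves of very high frequency, which act like the
reference beam in holography. A suitable finite combination of the $\alpha_j$
is then a square plus an interference term, which is linear in the low
frequency part of the potential. We arrange that the square is negligible for
$V$. For a competitor $Y$ it is nonnegative, and this gives an inequality
between the top eigenvalues of two finite matrices built from $\hat V$ and
$\hat Y$. The interference term involves only the components of the
frequencies transverse to the beam, so it vanishes when $d=1$. A second
perturbation, spread over many frequencies, forces the matrix of $Y$ to be
indexed by a rotated copy of the index set of $V$. Finally, $\alpha_2$ and
$\alpha_3$ turn the inequalities into equalities.

Using an identity for $\sum|\hat V|^2$ to locate the support of $\hat V$ is
also the main device of \cite{Liu}. Triple products of Fourier coefficients
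appear as spectral invariants in \cite{Ve}. Our Sobolev bounds follow
Br\"uning \cite{Br}, and Lemma \ref{pers} is a version of Fort's theorem on
generic continuity \cite{Fo}.

Section \ref{S2} collects the basic facts. Section \ref{S3} proves the
eigenvalue inequality, and Section \ref{S4} reduces it to rotated copies.
Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{S5}. The
appendix contains the expansion on which Section \ref{S3} rests.

\section{Basics}\label{S2}

Let $\Lambda=\{b:b\cdot\Gamma\subset2\pi\Z\}$. For a potential $Y$, let $[Y]$
be its mean and put
\[
\hat Y(b)=[Ye^{-ib\cdot x}]\quad(b\in\R^d),\qquad
\|Y\|_s^2=\sum_b|b|^{2s}|\hat Y(b)|^2 .
\]
Thus $\hat Y$ vanishes off the dual lattice of $Y$. Inner products of periodic
functions are normalized by the volume.

\subsection{The heat invariants}
For $b=(b_1,\dots,b_n)\in(\R^d)^n$ and $s\in[0,1]^n$, set
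\[
v(b,s)=\int_0^1|\zeta(r)|^2dr-\Big|\int_0^1\zeta(r)\,dr\Big|^2,\qquad
\zeta(r)=\sum_{l:\,s_l>r}b_l .
\]
This is a quadratic form in $b$, and $0\leq v\leq(\sum|b_l|)^2$. If
$\sum b_l=0$, it is unchanged when all $s_l$ are shifted by the same amount
modulo $1$. For a polynomial $\varphi$, define
\begin{equation}\label{I}
I_Y(\varphi)=\sum_{n\geq1}\frac1{n!}\sum_{b_1+\dots+b_n=0}
\hat Y(b_1)\cdots\hat Y(b_n)\int_{[0,1]^n}\varphi^{(n)}(v(b,s))\,ds .
\end{equation}

\begin{lemma}\label{formula}
For $j\geq1$ we have $\alpha_j(Y)=I_Y(\lambda^j)$. Hence $V\sim Y$ implies
$I_V=I_Y$. In particular,
\begin{equation}\label{first}
\alpha_1=[Y],\qquad\alpha_2=[Y^2],\qquad
\alpha_3=[Y^3+\tfrac12|\nabla Y|^2].
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{heat} is the mean of the heat kernel on the diagonal.
By the Feynman--Kac formula, the left side of \eqref{heat} is the mean over
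$x$ of $\mathbb E\exp(-t\int_0^1Y(x+\sqrt{2t}B(r))dr)$, where $B$ is a
standard Brownian bridge. The Gaussian variable $\sum b_l\cdot B(s_l)$ has
variance $v(b,s)$. Expanding the exponential gives
\[
1+\sum_{n\geq1}\frac{(-t)^n}{n!}\sum_{b_1+\dots+b_n=0}
\hat Y(b_1)\cdots\hat Y(b_n)\int_{[0,1]^n}e^{-tv(b,s)}ds .
\]
Since $\hat Y$ decays rapidly, we may expand this in powers of $t$.
\end{proof}

Adding a constant $c$ to $Y$ multiplies \eqref{heat} by $e^{-tc}$, and
$\alpha_1$ is the mean. So it suffices to treat potentials of mean zero. Let
$X$ be the Fr\'echet space of $\Gamma$-periodic potentials of mean zero.

For an integer $M\geq1$, let $\mathcal Y_M$ consist of the pairs $(A,Y)$,
where $A\in GL_d(\R)$, $\|A^{\pm1}\|\leq M$, and $Y$ is a potential of mean
zero with $\sup|Y|\leq M$ and $\supp\hat Y\subset\Lambda_Y:=A\Lambda$. We
usually omit $A$. Convergence in $\mathcal Y_M$ means convergence of $A$,
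together with convergence of $Y(A^{-T}x)$ in $X$. Every potential of mean zero
lies in some $\mathcal Y_M$. We fix $M$ until the proof of Theorem \ref{main}.

\begin{lemma}\label{tame}
Let $V\in X$, $Y\in\mathcal Y_M$ and $V\sim Y$. For every integer $s\geq1$,
\[
\big|\|Y\|_s^2-\|V\|_s^2\big|\leq C(\|Y\|_s+\|V\|_s)^{2-2/s},
\]
where $C$ depends only on $\Gamma$, $s$, $M$ and a bound for $\sup|V|$. In
particular $\|Y\|_s\leq C(1+\|V\|_s)$, and $\|Y\|_s/\|V\|_s\to1$ as
$\|V\|_s\to\infty$.
\end{lemma}

\begin{proof}
In $I_Y(\lambda^{s+2})$ the term $n=1$ vanishes, and the term $n=2$ is a
positive multiple of $\|Y\|_s^2$. A term with $n\geq3$ is a combination of
means of products of $n$ derivatives of $Y$, of total order $2h$, where
$h=s+2-n\leq s-1$. After integration by parts, each factor has order at most
$h$. For $h\geq1$ we use H\"older's inequality and the Gagliardo--Nirenberg
inequality
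\[
\|\nabla^lY\|_{L^{2h/l}}\leq C\|Y\|_{L^\infty}^{1-l/h}\|Y\|_h^{l/h}.
\]
They bound the term by
$C\|Y\|_{L^\infty}^{n-2}\|Y\|_{s-1}^2\leq C\|Y\|_s^{2-2/s}$. For $h=0$ this
bound is immediate. The same estimates hold for $V$.
\end{proof}

\subsection{Persistent pairs}
Let $\mathcal R=\{(V,Y)\in X\times\mathcal Y_M:V\sim Y\}$, and let
$\pr:\mathcal R\to X$ be the projection. The set $\mathcal R$ is closed. By
Lemma \ref{tame}, if $(V_k,Y_k)\in\mathcal R$ and $V_k$ converges, then $Y_k$
has a convergent subsequence. Hence $\pr$ maps closed sets to closed sets.

\begin{definition}
A pair $(V,Y)\in\mathcal R$ is \emph{persistent} if $\pr\U$ has nonempty
interior for every neighborhood $\U$ of $(V,Y)$ in $\mathcal R$.
\end{definition}

\begin{lemma}\label{pers}
\begin{enumerate}
\item There is a meagre set $E_M\subset X$ such that every
$(V,Y)\in\mathcal R$ with $V\notin E_M$ is persistent.
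\item Let $\U$ be a neighborhood of a persistent pair. There is a nonempty
open set $O\subset X$ such that each $V'\in O$ belongs to a persistent pair
$(V',Y')\in\U$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair that is not persistent has a closed neighborhood whose projection is
closed and has empty interior. Countably many such neighborhoods cover all
these pairs, which proves (1). For (2), take $\U$ closed and let $O$ be the
interior of $\pr\U$. The set $\mathcal R^*$ of persistent pairs is closed. So
$\pr(\U\cap\mathcal R^*)$ is closed. It contains $O\setminus E_M$, which is
dense in $O$.
\end{proof}

We always choose $\U$ so small that, for all $(V',Y')\in\U$,
\begin{equation}\label{wiener}
\sum_a(1+|a|)^3\big(|\hat V'(a)|+|\hat Y'(a)|\big)\leq C_1,
\end{equation}
where $C_1$ depends only on the given persistent pair. Trigonometric
polynomials are dense in $X$. If $V_0\in O$, then $O$ contains a
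$\|\cdot\|_{K-1}$-ball about $V_0$ for all large $K$.

\section{An eigenvalue inequality}\label{S3}

\begin{definition}
A \emph{probe} consists of a finite set $P\subset\Lambda$, a unit vector $\e$
for which the heights $r_p=\e\cdot p$ $(p\in P)$ are distinct, a finite
positive measure $\nu$ on $\R$ with no atom at any $r_p$, and a function
$\Theta:P\to\R$. Its weights are $w_{pp}=0$ and
\[
w_{pq}=w_{qp}=\frac{\nu((r_p,r_q))}{(r_q-r_p)^3}\qquad\text{for }r_p<r_q.
\]
\end{definition}

Let $\Omega\subset\R^d$ be a finite set with a labelling $\iota:\Omega\to P$,
not necessarily injective. For $b,b'\in\Omega$ write $p=\iota(b)$ and
$q=\iota(b')$, and define the Hermitian matrix
\begin{equation}\label{H}
H_{Y,\Omega}(b',b)=\Theta(p)\delta_{bb'}
+\hat Y(b'-b)\big(|b'-b|^2-(r_q-r_p)^2\big)w_{pq}.
\end{equation}
For $g\in O(d)$, the set $gP$ is labelled by $gp\mapsto p$. We call $\Omega$ a
\emph{realization} of the probe in $\Lambda_Y$ if $\Omega\subset\Lambda_Y$ and
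there is a unit vector $\e'$ with
\begin{equation}\label{real}
\e'\cdot(b'-b)=r_{\iota(b')}-r_{\iota(b)}\qquad(b,b'\in\Omega).
\end{equation}
We write $\lm$ for the largest eigenvalue.

\begin{proposition}\label{probe}
Let $(V,Y)$ be persistent. For every probe,
\[
\sup_\Omega\lm(H_{Y,\Omega})\geq\lm(H_{V,P}),
\]
where $\Omega$ runs over the realizations of the probe in $\Lambda_Y$.
\end{proposition}

The proof uses an expansion of $I_Y$ at a large frequency $N$. Fix integers
$m\geq1$ and $K\geq8m+9d+12$, and put
\[
\varepsilon=N^{-K},\qquad\xi(\mu)=\frac{\mu-N^2}{2N},\qquad
\omega(\mu)=\Big(\frac\mu{N^2}\Big)^{3K}(1+|\xi(\mu)|)^m .
\]
We abbreviate $\omega_b=\omega(|b|^2)$. Let $Y=Y_N\in\mathcal Y_M$ satisfy
\begin{equation}\label{class}
\|Y\|_s\leq C_sN^{s-K}\qquad\text{for all integers }s\geq K.
\end{equation}
Let $Y^\flat$ and $u$ be the parts of $Y$ with frequencies $|b|\leq N^{1/4}$
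and $|b|>N^{3/4}$, respectively. Set
\[
L=-\Delta+4Y^\flat,\qquad\mathcal E=\sum_b\omega_b^2|\hat u(b)|^2 .
\]
For a fixed real polynomial $\Phi$ of degree at most $2m$, let
\[
F(\mu)=(\mu/N^2)^{6K}\Phi(\xi(\mu)).
\]
There is a unique polynomial $\varphi$ with $\varphi(0)=\varphi'(0)=0$ and
$\frac12\int_0^1\varphi''(\sigma(1-\sigma)\mu)d\sigma=F(\mu)$. Put
$J_Y(\Phi)=I_Y(\varphi)$. This is a finite linear combination of heat
invariants.

\begin{lemma}\label{key}
As $N\to\infty$,
\begin{align}
J_Y(\Phi)&=\sum_bF(|b|^2)|\hat u(b)|^2
+O(N^{-1}\mathcal E+N^{-3}\varepsilon^2),\label{exp1}\\
J_Y(\Phi)&=\langle F(L)u,u\rangle+N^{-2}\sum_{b,b'}
\hat Y^\flat(b'-b)\hat u(b)\overline{\hat u(b')}\kappa(b,b')\notag\\
&\qquad+O(N^{-5/2}\mathcal E+N^{-3}\varepsilon^2).\label{exp2}
\end{align}
Here, with $\mu_t=|b+t(b'-b)|^2$,
\[
\kappa(b,b')=N^2\int_0^1\Big(4t(1-t)|b'-b|^2F''(\mu_t)
+\frac{2F(\mu_t)}{\mu_t}\Big)dt .
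\]
If $\deg\Phi<2m$, then for the pairs occurring in \eqref{exp2},
\begin{equation}\label{kappa}
|\kappa(b,b')|\leq C(1+|b'-b|)^{2m+2}\omega_b\omega_{b'} .
\end{equation}
\end{lemma}

Lemma \ref{key} is proved in the appendix. We also need the usual expansion in
divided differences. For any polynomial $G$,
\begin{equation}\label{dd}
G(L)e^{ib\cdot x}=\sum_{k\geq0}4^k\sum_{a_1,\dots,a_k}
\prod_{l=1}^k\hat Y^\flat(a_l)\;G[\mu_0,\dots,\mu_k]\,
e^{i(b+a_1+\dots+a_k)\cdot x},
\end{equation}
where now $\mu_l=|b+a_1+\dots+a_l|^2$.

\begin{proof}[\bf Proof of Proposition \ref{probe}]
Fix $\rho>1$, $\eta\in(0,1)$ and a neighborhood $\U$ of $(V,Y)$. Take $O$ from
Lemma \ref{pers} and a trigonometric polynomial $V_0\in O$.

\emph{Step 1: the test polynomial and the perturbation.} Let
\[
Z=\{\e\cdot(p+a):p\in P,\ a\in\{0\}\cup\supp\hat V_0\},\qquad
G_0(\xi)=Q(\xi)\prod_{z\in Z}(\xi-z)^2,
\]
where $Q$ is a real polynomial. A continuous $Q$ can give $G_0^2$ any
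prescribed nonnegative integrals over the intervals between consecutive
heights. By the Weierstrass theorem, we can therefore choose the polynomial
$Q$ so that the weights $w'_{pq}$ of the measure $G_0^2\,d\xi$ are within
$\eta$ of $w_{pq}$. Write $H'$ for \eqref{H} with these weights. By
\eqref{wiener}, $\|H-H'\|\leq C\eta$ for all potentials occurring in $\U$ and
all labelled sets.

Take $m>\deg G_0$ and $K$ large. Let $f$ be a unit eigenvector for
$\lm(H'_{V_0,P})$. Choose $\beta\in\Lambda$ with $N=|\beta|\to\infty$ and
$\beta-N\e$ bounded, so that $\xi(|\beta+p|^2)=\e\cdot p+O(1/N)$ for each
fixed $p\in\Lambda$. Put
\[
V_N=V_0+2\varepsilon\operatorname{Re}\sum_{p\in P}f_pe^{i(\beta+p)\cdot x}.
\]
Then $\|V_N-V_0\|_{K-1}\to0$. So for large $N$ there is $Y_N$ with
$(V_N,Y_N)\in\U$. The potentials $V_N$ satisfy \eqref{class}, and by Lemma
\ref{tame} so do the $Y_N$. Lemma \ref{key} applies to both (for $V_N$ with a
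larger $M$), and $J_{V_N}=J_{Y_N}$.

\emph{Step 2: the high frequencies of $Y_N$.} Let
$z_b=\varepsilon^{-1}\hat u(b)$, where $u$ is the high frequency part of
$Y_N$. For $\Phi=1+\xi^{2m}$, the function $F$ is comparable to $\omega^2$.
Thus \eqref{exp1} gives $\sum\omega_b^2|z_b|^2\leq C$. Then, for every $\Phi$
of degree at most $2m$, it gives
\begin{equation}\label{mom}
\sum_bF(|b|^2)|z_b|^2=2\sum_p\Phi(r_p)|f_p|^2+O(1/N).
\end{equation}
Let $\W_p=\{b\in\Lambda_{Y_N}:|\xi(|b|^2)-r_p|\leq N^{-1/4}\}$. Label
$\W=\bigcup_p\W_p$ by $\iota=p$ on $\W_p$. Use \eqref{mom} first with
$\Phi=(1+\xi^2)^{m-|P|}\prod_p(\xi-r_p)^2$, and then with the Lagrange
interpolation polynomials of the heights. We obtain
\begin{equation}\label{mass}
\sum_{b\notin\W}\omega_b^2|z_b|^2\to0,\qquad
\sum_{b\in\W_p}|z_b|^2\to2|f_p|^2 .
\end{equation}

\emph{Step 3: the inequality.} Now take $\Phi=G_0^2$. Then $F=G^2$ with
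$G(\mu)=(\mu/N^2)^{3K}G_0(\xi(\mu))$. The first term in \eqref{exp2} is
$\|G(L)u\|^2$, so it is nonnegative for $Y_N$.

For $V_N$ this term is $O(N^{-4}\varepsilon^2)$. To see this, apply \eqref{dd}
with $b=\pm(\beta+p)$. The $k$th divided differences are $O(N^{-k})$. Those
with $k=0,1$ are also $O(N^{-2})$, because $G_0$ has double zeros on $Z$.

Next let $b\in\W_p$ and $b'\in\W_q$, with $a=b'-b$ bounded. Then
$\xi(\mu_t)\to x_t=(1-t)r_p+tr_q$, and uniformly in such pairs,
\begin{align*}
\kappa(b,b')&=\int_0^1\big(t(1-t)|a|^2\Phi''(x_t)+2\Phi(x_t)\big)dt+o(1)\\
&=-2\big(|a|^2-(r_q-r_p)^2\big)w'_{pq}+o(1).
\end{align*}
For $p\neq q$ the second line follows from two integrations by parts. For
$p=q$ it holds because $\Phi(r_p)=\Phi''(r_p)=0$.

By \eqref{class}, $\sum_a(1+|a|)^{2m+3}|\hat Y_N(a)|\leq C$. Together with
\eqref{kappa} and \eqref{mass}, this shows that pairs outside $\W\times\W$ and
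pairs with large $|a|$ contribute arbitrarily little to \eqref{exp2}.

We now equate the two expansions \eqref{exp2}, multiply by
$-N^2/(2\varepsilon^2)$, and discard the square belonging to $Y_N$. The
diagonal terms are supplied by \eqref{mass}. With $z$ restricted to $\W$, the
result is
\begin{equation}\label{ineq}
\langle H'_{Y_N,\W}z,z\rangle\geq2\lm(H'_{V_0,P})-o(1),\qquad\|z\|^2\to2 .
\end{equation}
The factor $2$ comes from the two groups of frequencies $\pm(\beta+P)$.

\emph{Step 4: localization.} Cut $\R^d$ into cubes of side $\rho$ by a
randomly translated grid. Two points $b,b'$ are separated with probability at
most $\sqrt d\,|b'-b|/\rho$. By \eqref{wiener}, there is a grid for which
deleting all entries between different cubes changes the form in \eqref{ineq}
by at most $C/\rho$. Here $C$ depends only on the probe and on $C_1$. Hence
the part $\Omega$ of $\W$ in some cube satisfies
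\[
\lm(H_{Y_N,\Omega})\geq\lm(H_{V_0,P})-C/\rho-C\eta-o(1).
\]
Since $\xi(|b'|^2)-\xi(|b|^2)=(b'-b)\cdot(b+b')/(2N)$, equation \eqref{real}
holds up to $o(1)$ with $\e'=b_0/|b_0|$, for any $b_0\in\Omega$.

Keep $\rho$ fixed, let $\U$ shrink to $(V,Y)$ and let $\eta\to0$, taking $N$
large each time. Translate the sets $\Omega$ so that they contain $0$. Their
diameters are at most $\sqrt d\rho$. So along a subsequence $A^{-1}\Omega$ and
its labelling are constant, and $\e'$ converges. The limit is a realization
$\Omega$ in $\Lambda_Y$ with $\lm(H_{Y,\Omega})\geq\lm(H_{V,P})-C/\rho$. Since
$\rho$ is arbitrary, the proof is complete.
\end{proof}

\section{Reduction to rotated copies}\label{S4}

A realization need not resemble $P$. In this section we show that it is enough
to consider rotated copies of $P$. Given symmetric weights $W_{pq}$ with
$W_{pp}=0$, put
\[
\M_{Y,g}(q,p)=\Theta(p)\delta_{pq}+W_{pq}\hat Y(g(q-p)),\qquad p,q\in P .
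\]
For fixed $Y$, only finitely many matrices occur as $g$ runs over $O(d)$.

\begin{proposition}\label{rigid}
Let $d\geq2$. For every finite $P\subset\Lambda$ there are weights
$W_{pq}=W_{qp}>0$ $(p\neq q)$ such that, for every persistent pair $(V,Y)$ and
every $\Theta:P\to\R$,
\begin{equation}\label{star}
\mathfrak m(Y):=\max_{g\in O(d)}\lm(\M_{Y,g})\geq\lm(\M_{V,I}).
\end{equation}
\end{proposition}

\begin{lemma}\label{dich}
Fix a lattice $\Lambda'$. For almost every unit vector $\e$, the following
holds for all probes with direction $\e$. A realization in $\Lambda'$ either
lies in an affine hyperplane, or is a translate of a labelled subset of $gP$
for some $g\in O(d)$.
\end{lemma}

\begin{proof}
Almost every $\e$ has two properties. First, $\e\cdot n\neq0$ for
$n\in\Lambda\setminus\{0\}$. Second, $|R^T\e|\neq1$ for each of the countably
many non-orthogonal linear maps $R$ with $R\Lambda'\subset\mathbb Q\Lambda$.

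By \eqref{real} and the first property, every integer relation among the
differences $b'-b$ also holds among the $\iota(b')-\iota(b)$. Suppose that the
differences span $\R^d$. Then there is a linear map $R$ with
$R(b'-b)=\iota(b')-\iota(b)$ and $R\Lambda'\subset\mathbb Q\Lambda$. By
\eqref{real}, $R^T\e=\e'$. Hence $R$ is orthogonal, and we take $g=R^{-1}$.
\end{proof}

\begin{lemma}\label{usc}
The function $\mathfrak m$ is upper semicontinuous on $\mathcal Y_M$.
\end{lemma}

\begin{proof}
Let $Y_k\to Y$ and $g_k\to g$. Call $p,q\in P$ equivalent if
$g_k(q-p)\in\Lambda_{Y_k}$. Along a subsequence this equivalence relation does
not depend on $k$. Then $\M_{Y_k,g_k}$ is block diagonal, and each block
converges to a principal submatrix of $\M_{Y,g}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{rigid}]
Since $d\geq2$, there is a unit vector $\e_0$ that is neither parallel nor
orthogonal to any nonzero difference of points of $P$. Put $s_p=\e_0\cdot p$.
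Choose $h>0$ smaller than all gaps between the $s_p$, and choose $x_0$ with
$4\delta:=\min_p\dist(s_p,x_0+h\Z)>0$. For $s_p<s_q$ define
\[
W_{pq}=W_{qp}=\frac{|q-p|^2-(s_q-s_p)^2}{(s_q-s_p)^3}\;
\#\big((x_0+h\Z)\cap(s_p,s_q)\big)>0 .
\]
Fix $\Theta$, a large integer $\ell$, and a neighborhood $\U$ of $(V,Y)$. Take
$O$ from Lemma \ref{pers} and a trigonometric polynomial $V_0\in O$. Let
$\lambda_0=\lm(\M_{V_0,I})$, with unit eigenvector $f$.

\emph{Step 1: the perturbation.} Choose $c_*\in\Lambda$ with
$D=|c_*|\to\infty$, such that the angle between $c_*$ and $\e_0$ tends to
$\pi/4$. In this proof $o(1)$ refers to $D\to\infty$. Let
$\rho_1=D^{1-1/(2d)}$, $\rho_2=D^{1-1/(4d)}$ and
\begin{align*}
\A&=\{n\in\ell\Lambda:|n|\leq\rho_1,\ \dist(\e_0\cdot n-t,h\Z)\leq\delta\},\\
\CC&=c_*+\{n\in\ell\Lambda:|n|\leq\rho_2\}.
\end{align*}
By averaging over $t\in[0,h]$, we can choose $t=t(D)$ so that
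$|\A|\geq C_\ell^{-1}D^{d-1/2}$. With $K$ large and $\tau=D^{-K}$, set
\[
V_D=V_0+2\tau|\CC|^{-1/2}\sum_{a\in\CC}\cos(a\cdot x).
\]
Then $\|V_D-V_0\|_{K-1}\to0$, so there is a persistent pair $(V_D,Y_D)\in\U$.
Also $\|V_D\|_{K+1}\to\infty$, and Lemma \ref{tame} gives
$\|Y_D\|_{K+1}^2=(2+o(1))\tau^2D^{2K+2}$. Therefore
\begin{equation}\label{tail}
\sum_{|a|\geq D-2\rho_2}|\hat Y_D(a)|^2\leq(2+o(1))\tau^2 .
\end{equation}
A hyperplane $\Pi$ through $0$ contains $O(r^{d-1})$ points of $\Lambda_{Y_D}$
of length at most $r$, for $r\geq1$. So by the Cauchy--Schwarz inequality,
uniformly in $\Pi$,
\begin{equation}\label{hyp}
\sum_{a\in\Pi,\ |a|\geq D/2}|a|^2|\hat Y_D(a)|\leq C\tau D^{2+(d-1)/2}.
\end{equation}

\emph{Step 2: a large probe.} Let $P_1=\A+P$, $P_2=\CC+P$ and
$P'=P_1\cup P_2$. Choose $\e$ as in Lemma \ref{dich} for
$\Lambda'=\Lambda_{Y_D}$, with $|\e-\e_0|\leq D^{-2}$. Put
$\Theta(n+p)=\Theta(p)$ on $P_1$ and $\Theta=0$ on $P_2$. The measure is
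$\nu=\nu_1+\nu_2$, defined as follows.

Let $T>0$ be a constant, to be fixed below. The measure $\nu_1$ is a point
mass at $D/2$, which separates the heights of $P_1$ from those of $P_2$. All
differences between $P_2$ and $P_1$ lie within $2\rho_2=o(D)$ of $c_*$. We can
thus choose the mass so that its weights satisfy
\begin{equation}\label{norm}
\big(|q-p|^2-(r_q-r_p)^2\big)w_{pq}=\frac{(1+o(1))T}{\tau|\A|^{1/2}}
\qquad(p\in P_1,\ q\in P_2).
\end{equation}
The first factor on the left is $(\frac12+o(1))D^2$.

The measure $\nu_2$ is the counting measure on
$(x_0+t+h\Z)\cap[-2\rho_1,2\rho_1]$. Every height is at distance at least
$2\delta$ from its atoms. So its weights are bounded in terms of $h$ and
$\delta$ alone. They vanish on $P_2\times P_2$.

Write $H=B+H^{(2)}$, where $B$ comes from $\nu_1$, and $H^{(2)}$ comes from
$\nu_2$ and $\Theta$. We record three facts.

(i) If a realization $\Omega$ in $\Lambda_{Y_D}$ lies in an affine hyperplane,
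then
\[
\|B_{Y_D,\Omega}\|=O\big(D^{(d-1)/2}|\A|^{-1/2}\big)=o(1),\qquad
\|H^{(2)}_{Y_D,\Omega}\|\leq C_2 .
\]
The first bound follows from \eqref{hyp} and \eqref{norm}, since a nonzero
entry of $B$ has $|b'-b|\geq|r_q-r_p|\geq D/2$. The second follows from
\eqref{wiener}, and $C_2$ is independent of $T$, $\ell$, $\U$ and $D$. We
enlarge $C_2$ so that it also bounds the norms of the matrices $\M$ for all
potentials occurring in $\U$, and we fix $T=2C_2+2$.

(ii) Up to an error of norm $C/\ell+o(1)$, uniformly in $g$, the matrix
$H^{(2)}_{Y_D,gP'}$ is the direct sum of copies of $\M_{Y_D,g}$ on the sets
$n+P$, $n\in\A$, and of zero on $P_2$. Indeed, inside $n+P$ the weights are
$W_{pq}+o(1)$ by the choice of $\A$. Every other nonzero entry joins points at
distance at least $\ell/C$, and \eqref{wiener} applies. The same holds for
$H^{(2)}_{V_D,P'}$, with blocks $\M_{V_0,I}$.

(iii) Define unit vectors on $P_1$ and $P_2$ by $f_1(n+p)=|\A|^{-1/2}f_p$ and
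$f_2(c+p)=|\CC|^{-1/2}f_p$. Then
\[
\langle B_{V_D,P'}f_1,f_2\rangle=T+o(1).
\]
Indeed, $\hat V_D(c+q-n-p)\neq0$ exactly when $q=p$ and $c-n\in\CC$. Since
$\rho_1=o(\rho_2)$, there are $(1-o(1))|\A||\CC|$ such pairs $(n,c)$.

\emph{Step 3: we claim that $\|B_{Y_D,gP'}\|\leq T+o(1)$, uniformly in $g$.}
First apply Proposition \ref{probe} to $(V_D,Y_D)$ and the auxiliary probe
$(\A\cup\CC,\e,\nu_1,0)$. As in (iii), the matrix of $V_D$ has top eigenvalue
at least $T-o(1)$. As in (i), realizations in hyperplanes give $o(1)$. By
Lemma \ref{dich}, there is $g_0\in O(d)$ such that the off-diagonal block of
$B_{Y_D,g_0(\A\cup\CC)}$ has norm at least $T-o(1)$. Its Hilbert--Schmidt norm
is at least as large, so \eqref{norm} gives
\[
\sum_{a\in g_0(\CC-\A)}|\hat Y_D(a)|^2\geq(1-o(1))\tau^2 .
\]
Let $\Sigma=g_0(\CC-\A)\cup g_0(\A-\CC)$. The two parts are disjoint and carry
equal mass. So by \eqref{tail},
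\begin{equation}\label{off}
\sum_{|a|\geq D-2\rho_2,\ a\notin\Sigma}|\hat Y_D(a)|^2=o(\tau^2).
\end{equation}
Since $\ell$ is large, distinct points of $\Sigma$ are more than
$\operatorname{diam}P$ apart.

Now fix $g$. Split the block of $B_{Y_D,gP'}$ with rows in $P_2$ and columns
in $P_1$ as $B'+B''$, where $B'$ contains the entries with frequency in
$\Sigma$. By \eqref{norm}, \eqref{off} and $|P_1|=|P||\A|$, the
Hilbert--Schmidt norm of $B''$ is $o(1)$.

Each row of $B'$ has at most one nonzero entry in each set $n+P$, hence at
most $|\A|$ in total. The frequencies in a column lie within $2\rho_2$ of
$gc_*$, so they are disjoint from their negatives. By \eqref{tail} and
\eqref{norm}, each column therefore has squared norm at most
$(1+o(1))T^2/|\A|$. Applying the Cauchy--Schwarz inequality in each row,
\[
\|B'z\|^2\leq|\A|\sum_{q,p}|B'(q,p)|^2|z_p|^2\leq(1+o(1))T^2\|z\|^2 .
\]
This proves the claim.

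\emph{Step 4: conclusion.} Let $\psi(x)=x/2+\sqrt{x^2/4+T^2}$ be the top
eigenvalue of $\left(\begin{smallmatrix}x&T\\T&0\end{smallmatrix}\right)$. For
$|x|\leq C_2$ we have $\psi(x)>C_2+1$ and $\psi'(x)\geq1/4$. By (ii), (iii)
and Step 3,
\begin{align*}
\lm(H_{V_D,P'})&\geq\psi(\lambda_0)-C/\ell-o(1),\\
\lm(H_{Y_D,gP'})&\leq\psi(\mathfrak m(Y_D))+C/\ell+o(1).
\end{align*}
Apply Proposition \ref{probe} to the large probe. By (i), realizations in
hyperplanes give at most $C_2+o(1)$, which is too small. By Lemma \ref{dich},
all other realizations give principal submatrices of some $H_{Y_D,gP'}$. Hence
\[
\mathfrak m(Y_D)\geq\lambda_0-C/\ell-o(1).
\]
Let $\U$ shrink to $(V,Y)$ and let $\ell\to\infty$, taking $D$ large each
time. Then $V_0\to V$ and $Y_D\to Y$, and Lemma \ref{usc} gives \eqref{star}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{S5}

\begin{lemma}\label{finite}
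For every $\eta>0$ there is a dense set $\mathcal D_\eta\subset X$ with the
following property. Suppose that $V\in\mathcal D_\eta$, $Y\sim V$, and
\eqref{star} holds for all $P$ and $\Theta$. Then $\sup_x|Y(gx+y)-V(x)|<\eta$
for some $g\in O(d)$ and $y\in\R^d$.
\end{lemma}

\begin{proof}
Let $\mathbf a_1,\dots,\mathbf a_d$ be a basis of $\Lambda$. For $n_0\geq1$
let
\[
\B=\Big\{\sum n_i\mathbf a_i:n_i\in\Z,\ 0\leq n_i\leq n_0\Big\},\qquad
S_0=(\B-\B)\setminus\{0\}.
\]
Take $z\in\Lambda$ so long that $\B-\B$, $z+\B$ and $-z-\B$ are disjoint. Let
$S_1=S_0\cup(z+\B)\cup(-z-\B)$. Choose linearly independent, pairwise
non-orthogonal $c_1,\dots,c_d\in\Lambda$ with $|c_1|>2\max_{S_1}|a|$ and
$|c_{i+1}|>2|c_i|$. Let $S=S_1\cup\{\pm c_1,\dots,\pm c_d\}$.

The only vectors of $S$ of length $|c_i|$ are $\pm c_i$. Call $(a,a',a'')\in
S^3$ a \emph{triangle} if $a+a'+a''=0$. No triangle contains any $\pm c_i$.

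Let $\mathcal D_\eta$ consist of all $V\in X$ for which, with some such
choices, the following hold:
\begin{itemize}
\item $\supp\hat V=S$ and $2\sum_{a\notin S_0}|\hat V(a)|<\eta$;
\item the phases $\theta_a=\arg\hat V(a)$, one from each pair $\pm a$ in
$S_1$, are linearly independent over $\mathbb Q$ together with $\pi$.
\end{itemize}
This set is dense, since $n_0$ is arbitrary and the coefficients outside $S_0$
may be arbitrarily small. Let $V$ and $Y$ be as in the statement.

\emph{Step 1: moduli.} Given positive numbers $(t_a)_{a\in S}$, take
$P=\{0\}\cup S$, $\Theta(0)=0$ and $\Theta(a)=-TW_{0a}^2/t_a$. As
$T\to\infty$, second order perturbation theory gives
$\lm(\M_{Y,g})=T^{-1}\sum_St_a|\hat Y(ga)|^2+O(T^{-2})$. So \eqref{star}
implies
\[
\max_g\sum_{a\in S}t_a|\hat Y(ga)|^2\geq\sum_{a\in S}t_a|\hat V(a)|^2 .
\]
Let $\mathfrak G=\{g:\supp\hat Y\subset gS\}$. Since $[Y^2]=[V^2]$, the sum
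$\sum_S|\hat Y(ga)|^2$ equals $\sum_S|\hat V(a)|^2$ for $g\in\mathfrak G$ and
is smaller otherwise. Only finitely many vectors $(|\hat Y(ga)|)_{a\in S}$
occur. Taking $t_a=1+\delta s_a$ with $\delta\downarrow0$, we find that
$\mathfrak G\neq\emptyset$ and
\begin{equation}\label{conv}
\max_{g\in\mathfrak G}\sum_{a\in S}s_a|\hat Y(ga)|^2\geq
\sum_{a\in S}s_a|\hat V(a)|^2\qquad\text{for all }s\in\R^S .
\end{equation}
In particular, $\supp\hat Y$ contains a vector of length $|c_i|$. It must
equal $\pm gc_i$ for every $g\in\mathfrak G$. The $c_i$ are a pairwise
non-orthogonal basis, so $\mathfrak G=\{g,-g\}$ for a single $g$. Replace $Y$
by $Y\circ g$, which preserves the hypotheses. Then \eqref{conv} gives
\begin{equation}\label{mod}
|\hat Y(a)|=|\hat V(a)|\qquad\text{for all }a\in\R^d .
\end{equation}

\emph{Step 2: triple products.} Fix a triangle $(a,a',a'')$, and write
$t_Y=\operatorname{Re}\hat Y(a)\hat Y(a')\hat Y(a'')$. Take
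$P=\{0,a,a+a',c_1,\dots,c_d\}$ and
\[
\Theta(0)=0,\qquad\Theta(c_i)=-T,\qquad\Theta(a)=\Theta(a+a')=-T^2 .
\]
Then $\lm(\M_{Y,g})=T^{-1}\sum_iW_{0c_i}^2|\hat Y(gc_i)|^2+O(T^{-2})$. If
$g\neq\pm I$, then some $\hat Y(gc_i)$ vanishes, while
$|\hat Y(gc_i)|\leq|\hat V(c_i)|$ for all $i$. So for large $T$, only
$g=\pm I$ can satisfy \eqref{star}. The matrices $\M_{Y,\pm I}$ are complex
conjugate. Hence $\lm(\M_{Y,I})\geq\lm(\M_{V,I})$.

The graph of these two matrices is the cycle $0,a,a+a'$, with leaves $c_i$
attached at $0$. By \eqref{mod},
\[
\det(\lambda-\M_{Y,I})-\det(\lambda-\M_{V,I})
=2W_{0,a}W_{a,a+a'}W_{a+a',0}(\lambda+T)^d(t_V-t_Y).
\]
If $t_Y<t_V$, then $\det(\lambda-\M_{Y,I})>0$ for all
$\lambda\geq\lm(\M_{V,I})\geq0$, a contradiction. Thus $t_Y\geq t_V$ for every
triangle.

On the other hand, \eqref{first} and \eqref{mod} give $[Y^3]=[V^3]$. This says
that $t_Y$ and $t_V$ have the same sum over all triangles. Therefore
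$t_Y=t_V$ for every triangle.

\emph{Step 3: phases.} Let $\theta'_a=\arg\hat Y(a)$. We work modulo $2\pi$.
By Step 2, $\theta'_a+\theta'_{a'}+\theta'_{a''}
=\pm(\theta_a+\theta_{a'}+\theta_{a''})$ for each triangle. For distinct
$p,q\in\B$ put $x_{pq}=\theta_{z+p}+\theta_{q-p}-\theta_{z+q}$, and define
$x'_{pq}$ in the same way from $\theta'$. Then $x'_{pq}=s_{pq}x_{pq}$ with
signs $s_{pq}=s_{qp}$.

For distinct $p,q,r\in\B$, the sum $x'_{pq}+x'_{qr}+x'_{rp}$ is the phase of
the triangle $(q-p,r-q,p-r)$. Hence
\[
s_{pq}x_{pq}+s_{qr}x_{qr}+s_{rp}x_{rp}
=\pm(\theta_{q-p}+\theta_{r-q}+\theta_{p-r}).
\]
By rational independence, the coefficient of $\theta_{z+q}$ on the left
vanishes, that is, $s_{pq}=s_{qr}$. So all the signs agree. Replacing $Y$ by
$Y(-x)$ if necessary, we may assume that they are $+1$.

Then $\phi=\theta'-\theta$ satisfies $\phi_{q-p}=\phi_{z+q}-\phi_{z+p}$.
Choose $y$ with $y\cdot\mathbf a_i=\phi_{\mathbf a_i}$ for all $i$. It follows
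that $\phi_{z+p}=\phi_z+y\cdot p$ on $\B$, and so $\phi_a=y\cdot a$ on $S_0$.
Thus $Y(x-y)$ and $V(x)$ have the same Fourier coefficients on $S_0$. By
\eqref{mod}, they differ by at most $2\sum_{a\notin S_0}|\hat V(a)|<\eta$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $(V,Y)$ be persistent. By Lemma \ref{pers}(2), there are persistent pairs
$(V_k,Y_k)\to(V,Y)$ with $V_k\in\mathcal D_{1/k}$. By Proposition \ref{rigid}
and Lemma \ref{finite},
\[
\sup_x|Y_k(g_kx+y_k)-V_k(x)|<1/k
\]
for some $g_k\in O(d)$ and $y_k\in\R^d$. Since $Y_k\in\mathcal Y_M$, we may
take $y_k$ bounded. Passing to a subsequence gives $Y(gx+y)=V(x)$.

Thus, for every $M$, each persistent pair is congruent. By Lemma
\ref{pers}(1), the theorem holds with
$\mathcal G=\R+\big(X\setminus\bigcup_{M\geq1}E_M\big)$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
It suffices to show that $V\sim Y$. In case (1) this follows from
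\eqref{heat}.

In case (2), the function
$t\int e^{-t\lambda}(\mathcal N_V-\mathcal N_Y)\,d\lambda$ is smooth up to
$t=0$. By \eqref{heat} it has an expansion in the powers $t^{j-d/2}$, none of
which is an integer power. So all its coefficients vanish.

In case (3), let $K_t$ be the heat kernel of $-\Delta+V$ on $\R^d$. Then
\[
\sum_{\lambda\in\sigma_k(V)}e^{-t\lambda}=\sum_{\gamma\in\Gamma}
e^{-ik\cdot\gamma}\int_{\R^d/\Gamma}K_t(x+\gamma,x)\,dx .
\]
By the Gaussian bound on $K_t$, the terms with $\gamma\neq0$ add up to
$O(t^n)$ for every $n$. Hence $\sigma_k(V)$ determines the volume of the torus
and all the $\alpha_j(V)$. The same applies to $Y$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{key}}

By \eqref{class} and the Cauchy--Schwarz inequality,
\begin{equation}\label{l1}
\sum_b|\hat Y(b)||b|^{K-d}(1+|b|/N)^s\leq C_s\qquad(s\geq0).
\end{equation}
We can write $F(\mu)=\sum_{i=6K}^{6K+2m}\gamma_i(\mu/N^2)^i$ with
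$\gamma_i=O(N^{2m})$. The monomial $F=\mu^i$ corresponds to
$\varphi''(\lambda)=2(2i+1)!\,(i!)^{-2}\lambda^i$. In \eqref{I} the term $n=1$
vanishes, and $n$ is bounded independently of $N$.

\emph{Step 1: negligible terms.} Let $\chi(r)=(r/N)^{6K}(1+r/N)^{2m}$. For a
term of \eqref{I}, let $b^*=\max|b_l|$, which is bounded below because
$[Y]=0$. Since $v\leq(nb^*)^2$ and $n\geq2$,
\[
|\varphi^{(n)}(v)|\leq CN^{2m}\chi(b^*)^2 .
\]
So the terms with $b^*\leq nN^{3/4}$ contribute $O(N^{2m-3K})$.

Since $\sum b_l=0$, the second longest vector has length at least $b^*/n$.
Thus $\chi(b^*)^2$ is at most a constant times the product of the values of
$\chi$ at the two largest lengths. By \eqref{l1},
\[
\sum_b|\hat Y(b)|\chi(|b|)\leq CN^{d-K},\qquad
\sum_{|b|>N^{1/4}}|\hat Y(b)|\leq CN^{(d-K)/4}.
\]
So the terms with at least three vectors longer than $N^{1/4}$ contribute
$O(N^{2m+9(d-K)/4})$. Both errors are $O(N^{-3}\varepsilon^2)$, because
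$K\geq8m+9d+12$.

Every term not covered by these estimates has two vectors $b,-b'$ longer than
$N^{3/4}$, and $k=n-2$ vectors $a_1,\dots,a_k$ of length at most $N^{1/4}$.
Therefore, up to $O(N^{-3}\varepsilon^2)$,
\begin{equation}\label{sum}
J_Y(\Phi)=\sum_{k\geq0}\frac1{k!}\sum_{b'=b+a_1+\dots+a_k}
\prod_{l=1}^k\hat Y^\flat(a_l)\;\hat u(b)\overline{\hat u(b')}\,\mathcal K_k,
\end{equation}
where $\mathcal K_k=\frac12\int\varphi^{(k+2)}(v)\,ds$.

\emph{Step 2: the kernels.} Regard $[0,1]$ as a circle, and rotate it so that
$b$ sits at $0$ and $-b'$ at $\sigma$. Let $S\subset\{1,\dots,k\}$ index the
$a_l$ placed in $(0,\sigma)$. This has probability
$\sigma^{|S|}(1-\sigma)^{k-|S|}$. Let $t_l\in[0,1]$ be the distance from the
position of $a_l$ to $\sigma$, divided by the length of its arc. The $t_l$ are
independent and uniform. Splitting the variance $v$ over the two arcs gives
\[
v=\sigma(1-\sigma)\bar\mu+\sigma v_S+(1-\sigma)v_{S^c},\qquad
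\bar\mu=\Big|b+\sum_lt_la_l\Big|^2,
\]
where $v_S=v((a_l)_{l\in S},(t_l)_{l\in S})$. Define
\[
\T_{k_1,k_2}F(\mu)=\frac12\int_0^1\sigma^{k_1}(1-\sigma)^{k_2}
\varphi^{(k_1+k_2+2)}(\sigma(1-\sigma)\mu)\,d\sigma .
\]
Taylor's formula for polynomials gives the finite sum
\begin{equation}\label{Kk}
\mathcal K_k=\sum_S\sum_{n_1,n_2\geq0}\int_{[0,1]^k}
\frac{v_S^{n_1}v_{S^c}^{n_2}}{n_1!\,n_2!}\,
\T_{|S|+n_1,\,k-|S|+n_2}F(\bar\mu)\,dt .
\end{equation}

The operator $\T_{k_1,k_2}$ is symmetric in its indices, so assume
$k_1\leq k_2$ and put $h=k_1+k_2$. It annihilates $\mu^i$ for $i<h$. For
$i\geq h$, the beta integral gives
\[
\T_{k_1,k_2}\mu^i=\frac{(2i+1)!}{(2i+1-h)!}\cdot\frac{(i-k_1)!}{i!}\cdot
\frac{(i-k_2)!}{(i-h)!}\;\mu^{i-h}.
\]
Since $h\geq2k_1$, the first fraction contains the factors
$2i,2i-2,\dots,2i-2k_1+2$. These cancel the denominator of the second. So the
coefficient is a polynomial in $i$ of degree $h$, with leading coefficient
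$2^h$. For $h\leq6K$ it follows that
\begin{equation}\label{T}
\T_{k_1,k_2}F=2^hF^{(h)}+\sum_{l<h}C_{k_1,k_2,l}\,\mu^{l-h}F^{(l)} .
\end{equation}
In particular $\T_{0,0}F=F$ and $\T_{1,0}F=2F'+F/\mu$.

For $\mu\geq N^{3/2}/4$ we have $|F^{(l)}(\mu)|\leq CN^{-l}\omega(\mu)^2$.
Hence, in this range,
\begin{equation}\label{Tb}
\begin{aligned}
\T_{k_1,k_2}F&=4F''+O(N^{-5/2}\omega^2)&&\text{if }h=2,\\
\T_{k_1,k_2}F&=O(N^{-h}\omega^2)&&\text{for every }h.
\end{aligned}
\end{equation}
For $h\leq6K$ this follows from \eqref{T}. For $h>6K$, estimating each
monomial gives $O(N^{2m}\mu^{-h}\omega^2)$, which suffices because $h\geq4m$.

\emph{Step 3: comparison with $F(L)$.} Apply the Hermite--Genocchi formula to
the divided differences in \eqref{dd}, and symmetrize in $a_1,\dots,a_k$. This
shows that $\langle F(L)u,u\rangle$ is the right side of \eqref{sum} with
$\mathcal K_k$ replaced by
\[
\mathcal K_k'=4^k\int_{[0,1]^k}F^{(k)}\big(\bar\mu+v(a,t)\big)\,dt .
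\]
Let $\mathfrak a=1+\sum|a_l|\leq CN^{1/4}$. Then $v_S$, $v_{S^c}$ and $v(a,t)$
are at most $\mathfrak a^2$. Every $\mu$ between $\bar\mu$ and
$\bar\mu+v(a,t)$ satisfies $|\mu-|b|^2|\leq C\mathfrak a|b|$. Since
$|b|>N^{3/4}$ and $|b|/N\leq C(1+|\xi(|b|^2)|)$, we get
$\mu/|b|^2\to1$ and $\omega(\mu)\leq C\mathfrak a^m\omega_b$. The same holds
with $b'$ in place of $b$. Thus
\begin{equation}\label{wt}
\omega(\mu)^2\leq C\mathfrak a^{2m}\omega_b\omega_{b'} .
\end{equation}

We have $\mathcal K_0=\mathcal K'_0=F(|b|^2)$. By \eqref{Kk}--\eqref{wt} and
$\mathfrak a^2\leq CN$, the following hold up to errors
$O(N^{-5/2}\mathfrak a^{2m+4}\omega_b\omega_{b'})$:
\begin{align*}
\mathcal K_1&=\int_0^1\Big(4F'+\frac{2F}{\mu}
+8t(1-t)|a_1|^2F''\Big)(\bar\mu)\,dt,\\
\mathcal K'_1&=\int_0^1\big(4F'+4t(1-t)|a_1|^2F''\big)(\bar\mu)\,dt,\\
\mathcal K_2&=\mathcal K'_2=16\int_{[0,1]^2}F''(\bar\mu)\,dt,\qquad
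\mathcal K_k=\mathcal K'_k=0\quad(k\geq3).
\end{align*}
The only difference that remains is
$\mathcal K_1-\mathcal K_1'=N^{-2}\kappa(b,b')$. By \eqref{l1},
$\sum_a(1+|a|)^{2m+4}|\hat Y(a)|\leq C$. So the Cauchy--Schwarz inequality in
$b$ bounds the sum of the errors by $CN^{-5/2}\mathcal E$. This proves
\eqref{exp2}.

The same estimates show that the terms with $k\geq1$ in \eqref{sum} add up to
$O(N^{-1}\mathcal E)$. This proves \eqref{exp1}.

Finally, $N^2/\mu\leq C(1+|\xi(\mu)|)$ for $\mu\geq N^{3/2}/4$. If
$\deg\Phi<2m$, it follows that $N^2|F|/\mu\leq C\omega^2$. Since also
$N^2|F''|\leq C\omega^2$, estimate \eqref{kappa} follows from \eqref{wt}.
\qed

\end{document}
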